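\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\rk{{\rm rk}}
\def\Tr{{\rm Tr}}
\def\Id{{\rm Id}}
\def\vol{{\rm vol}}
\def\GL{{\rm GL}}
\def\ii{\sqrt{-1}}
\def\re{{\rm Re}\,}
\def\dS{\partial\Sigma}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Generalized K\"ahler Structures on Character Varieties]{The Hitchin--Kobayashi Correspondence over Bordered Riemann Surfaces and Generalized K\"ahler Structures on Character Varieties}
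\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we prove a Poisson counterpart of Hitchin's theorem that character varieties are hyperk\"ahler. We consider flat bundles over a Riemann surface with boundary, framed by weighted parallel flags along boundary arcs and circles. These include filtered local systems, Fock--Goncharov framed local systems and Stokes filtered local systems. Such a bundle is polystable if and only if it admits a smooth solution of Hitchin's equations with an oblique boundary condition. We deduce that the moduli space of stable objects is generalized K\"ahler, with any prescribed multiple of the Goldman bracket as its Poisson structure. For generic weights the metric is complete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hitchin--Kobayashi correspondence attaches a canonical metric to a stable bundle, and in doing so it puts a geometric structure on the moduli space. For flat bundles over a closed Riemann surface, the theorems of Donaldson and Corlette \cite{D1,C} lead to Hitchin's hyperk\"ahler metric on the character variety \cite{H1}. There are extensions to punctured surfaces with tame \cite{S2,Ko} or wild \cite{BB} singularities, in which the local monodromy data are fixed. When these data are left free, the moduli space is a holomorphic Poisson variety \cite{Go2,FR,Bo}; the spaces of Fock and Goncharov \cite{FG} are of this kind. Such a variety may have odd dimension, and the hyperk\"ahler metrics live only on its symplectic leaves.

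In the present paper we show that the whole Poisson variety is generalized K\"ahler. A generalized K\"ahler manifold \cite{GHR,G1} has two complex structures $I_\pm$, and Hitchin \cite{H2} showed that each of them carries a holomorphic Poisson structure. Conversely, one asks which Poisson structures arise in this way. The general constructions of Goto and Gualtieri \cite{Gt,G2} realize sufficiently small multiples of a Poisson structure on a compact K\"ahler manifold; see \cite{APS} for a recent account. Our construction needs neither compactness nor smallness.

We start from the correspondence for $I_\pm$-holomorphic bundles due to Hu, Moraru and Seyyedali \cite{HMS}, and from its extension to quiver bundles by Hu and Huang \cite{HH}. Both concern closed manifolds, and Hu and Huang ask what the correspondence says when the stability parameters vary. A Riemann surface $\Sigma$ is generalized K\"ahler with $I_-=-I_+$, and a flat bundle over it is $I_\pm$-holomorphic. We let $\Sigma$ have a boundary, and we place the quiver data there, as nested parallel subbundles $V_i$ with weights $\tau_i>0$. In the interior we impose the $\alpha$-Hermitian--Einstein equation of \cite{HMS}. On the boundary we impose an oblique derivative condition. The parameter $\alpha$ and the angle of obliqueness combine into one complex number $\lambda$ with $\re\lambda>0$, and we call the solutions $(\lambda,\tau)$-harmonic metrics (Definition \ref{def:harm}).

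\begin{theorem}[= Theorem \ref{thm:HK}]
A framed flat bundle over a compact Riemann surface with boundary is $\tau$-polystable if and only if it admits a $(\lambda,\tau)$-harmonic metric. This metric is smooth up to the boundary, and it is unique up to automorphisms.
\end{theorem}

Written in a unitary gauge, the boundary value problem is unchanged by $\lambda\mapsto\lambda^{-1}$. Its space of solutions is therefore identified with the moduli space in two ways. This gives the two complex structures in our main theorem.

\begin{theorem}[= Theorem \ref{thm:main}]
Let $M_\tau$ be the moduli space of $\tau$-stable framed flat bundles of rank $r$, and let $\sigma$ be its Goldman Poisson structure. For every $\lambda$ with $\re\lambda>0$, the manifold $M_\tau$ carries a generalized K\"ahler structure of symplectic type $(F,I_+,I_-)$ with the following properties.
\begin{enumerate}
\item $I_+$ is the natural complex structure, and the associated holomorphic Poisson structure is $(\lambda^{-1}-\lambda)\sigma$.
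\item If $\tau$ is generic, then the metric is complete.
\item The structure depends smoothly on $(\lambda,\tau)$ as long as the bundle remains stable, and $[F]=\frac{2\pi}{r}\sum_i\tau_i\,c_1(\Hom(\mathbf V_i,\mathbf E))$, where $(\mathbf E,\mathbf V_i)$ is the universal family.
\end{enumerate}
\end{theorem}

After rescaling, every multiple $t\sigma$ with $t\in\mathbb C$ is realized in the class given by (3) (Corollary \ref{cor:all}). When $\Sigma$ is a disc and $\tau$ is generic, $M_\tau$ is projective. So we also obtain compact generalized K\"ahler manifolds with arbitrarily large Poisson structure in a fixed class.

Let us indicate the closest earlier work and the ideas that we borrow. Donaldson \cite{D2} solved the Dirichlet problem for Hitchin's equations, which leads to an infinite-dimensional hyperk\"ahler manifold. For $\lambda=1$ and no flags, our problem is the Neumann problem, and its solutions lie in one of the K\"ahler submanifolds that Baraglia and Schaposnik \cite{BS} found in the Hitchin moduli space of the double of $\Sigma$. Hitchin \cite{H2} constructed generalized K\"ahler structures on instanton moduli spaces; see also \cite{BCG}. In \cite{AGJ}, moduli spaces of flat connections appear in a different role, as holomorphic symplectic manifolds which integrate the generalized K\"ahler structures of compact Lie groups. Our existence proof uses the continuity method of Uhlenbeck and Yau \cite{UY,LT} and the limiting argument of Simpson \cite{S1}; flag-valued fields in the interior were treated by Mundet i Riera \cite{Mu}. The linear algebra in Proposition \ref{prop:GK} is modelled on the generalized K\"ahler quotient of Lin and Tolman \cite{LiT}. To our knowledge, the boundary value problem and the two theorems above are new.

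Some questions remain. We treat only the group $\GL_r(\mathbb C)$. Our metrics depend on the conformal structure of $\Sigma$ and on auxiliary boundary densities, and we do not claim that they satisfy any curvature equation. It would be interesting to know whether the non-compact ones can be deformed to generalized Calabi--Yau metrics, and whether the hyperk\"ahler metrics of \cite{Ko,BB} are recovered when the boundary is pushed to infinity.

\section{Setups}

We shall only need the following class of generalized K\"ahler structures.

\begin{definition}(\cite[\S2.2]{APS})
A {\em generalized K\"ahler structure of symplectic type} consists of a symplectic form $F$ and two integrable complex structures $I_\pm$ such that
\begin{equation}\label{eq:GK}
F(I_+u,u')=-F(u,I_-u'),\qquad F(u,I_+u)>0\quad(u\neq0).
\end{equation}
\end{definition}

The symmetric part $g$ of $F(\cdot,I_+\cdot)$ is a Riemannian metric. Taking for $b$ the skew part, with the appropriate sign, one gets a generalized K\"ahler structure $(I_+,I_-,g,b)$ in the usual sense. The bivector $\frac12[I_-,I_+]g^{-1}$ equals $(I_+-I_-)F^{-1}$, and it is the real part of an $I_+$-holomorphic Poisson structure \cite{H2}, \cite[\S2]{APS}. The latter is therefore a universal multiple of the $(2,0)$-part of $F^{-1}$. We fix the normalization by calling
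\[
\{f,f'\}_F=F(X_f,X_{f'}),\qquad F(X_f,\cdot)=df,
\]
the {\em associated holomorphic Poisson structure}; here $f,f'$ are local $I_+$-holomorphic functions.

Throughout, $\Sigma$ is a compact connected Riemann surface with non-empty smooth boundary.

\begin{definition}
\begin{enumerate}
\item A {\em marking} of $\Sigma$ is a finite family $\{C_i\}_{i\in Q_0}$, possibly empty, in which each $C_i$ is a closed arc in $\dS$ or a component of $\dS$. The $C_i$ may overlap or coincide.
\item A {\em framed flat bundle} $\mathcal E=(E,\nabla,V)$ is a flat complex vector bundle $(E,\nabla)$ over $\Sigma$ with parallel subbundles $V_i\subset E|_{C_i}$, such that at every $x\in\dS$ the subspaces $V_i(x)$ with $x\in C_i$ are totally ordered by inclusion. We write $r=\rk E$ and $r_i=\rk V_i$.
\item A {\em morphism} is a parallel bundle map which respects each $V_i$. A parallel subbundle $E'\subset E$ is framed by the subbundles $E'\cap V_i$.
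\item Given weights $\tau_i>0$, we put
\[
\deg_\tau(E')=\sum_{i\in Q_0}\tau_i\,\rk(E'\cap V_i),\qquad \mu_\tau(E')=\frac{\deg_\tau(E')}{\rk E'}.
\]
We call $\mathcal E$ {\em $\tau$-stable} (respectively, {\em $\tau$-semistable}) if $\mu_\tau(E')<\mu_\tau(E)$ (respectively, $\leq$) for all parallel subbundles $0\neq E'\neq E$. It is {\em $\tau$-polystable} if it is a direct sum of $\tau$-stable framed flat bundles of equal slope.
\item With $r$ and the $r_i$ fixed, $\tau$ is {\em generic} if every $\tau$-semistable object is $\tau$-stable.
\end{enumerate}
\end{definition}

Stability depends only on the signs of the finitely many linear forms
\begin{equation}\label{eq:walls}
\sum_i\tau_i(rk_i-kr_i),\qquad 0<k<r,\quad 0\le k_i\le r_i.
\end{equation}
If $r$ and the $r_i$ have no common factor, then none of these forms is identically zero. Their kernels are then the walls, and every $\tau$ off the walls is generic.

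Let $G=\GL_r(\mathbb C)$, and let $\mathcal X=\Hom(\pi_1\Sigma,G)/\!\!/G$ be the character variety.

\begin{proposition}\label{prop:moduli}
\begin{enumerate}
\item Every endomorphism of a $\tau$-stable object is a scalar.
\item The isomorphism classes of $\tau$-stable objects of fixed ranks form a smooth quasi-projective variety $M_\tau$. If $\tau$ is generic, then the natural map $M_\tau\to\mathcal X$ is proper.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An endomorphism $f$ satisfies $\deg_\tau(\ker f)+\deg_\tau({\rm im}\,f)\geq\deg_\tau(E)$. By stability it is zero or invertible. Apply this to $f$ minus an eigenvalue.

(2) Framed flat bundles trivialized at a base point form a closed subvariety
\[
\mathcal R\subset\Hom(\pi_1\Sigma,G)\times\prod_i{\rm Gr}(r_i,r).
\]
We may take $\tau$ rational without changing the signs of \eqref{eq:walls}, and we use it to polarize the product of Grassmannians. A one-parameter subgroup has a limit at a point of $\mathcal R$ exactly when its filtration consists of parallel subbundles $E'$. Its Hilbert--Mumford weight is then a positive combination of the numbers $\mu_\tau(E)-\mu_\tau(E')$. So $\tau$-stability and $\tau$-semistability are the notions of geometric invariant theory for ${\rm PGL}_r$ \cite{MFK,K}. The semistable quotient is projective over $\mathcal X$, and by (1) the action on the stable locus is free. It remains to see that $\mathcal R$ is smooth at stable points.

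For a boundary circle $S$, let $\mathcal Y_S$ be the variety of framed flat bundles over $S$, trivialized at a point which is not an endpoint of any arc. It is smooth. Indeed, choose the flag at that point and go once round $S$. Whenever an arc $C_i$ begins, $V_i$ is chosen in the Grassmannian of subspaces between its neighbours in the current flag. Finally the monodromy is any element carrying the last flag to the first, and such elements form a torsor under a parabolic subgroup.

Now $\mathcal R$ is the fibre over $1$ of the map $G^{2\,{\rm genus}(\Sigma)}\times\prod_S\mathcal Y_S\to G$ given by the usual relation in $\pi_1\Sigma$. Let $\xi$ annihilate the image of its differential under the trace form. Varying the handle generators and letting $G$ act on each $\mathcal Y_S$ shows, as in \cite{Go1}, that $\xi$ commutes with the monodromy. Hence $\xi$ is a parallel section of $\End E$. At any $x\in\dS$ other than an endpoint, we may also insert into the parallel transport an element of the stabilizer of the flag at $x$. So $\xi(x)$ lies in the nilradical of that stabilizer. Thus $\xi$ is a nilpotent endomorphism of $\mathcal E$, and it vanishes by (1). The map is therefore a submersion at stable points.
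\end{proof}

As usual, the tangent space of $M_\tau$ at $\mathcal E$ is $\mathcal Z/\mathcal B$. Here $\mathcal Z$ consists of the pairs $(a,v)$, with $a\in\Omega^1(\End E)$ and with $v_i\in C^\infty(C_i,\Hom(V_i,E/V_i))$ tangent to the flag manifold at every boundary point, which solve the linearized equations
\[
\nabla a=0,\qquad \nabla v_i+a|_{V_i}\equiv0\mod V_i .
\]
The subspace $\mathcal B$ consists of the pairs $\xi^\sharp=(\nabla\xi,\,-\xi|_{V_i}\bmod V_i)$ with $\xi\in\Omega^0(\End E)$.

Let $\kappa\in\Omega^1(\End E)$, and let $\kappa_i$ be a one-form on $\dS$, supported in $C_i$, with values in $\Hom(E/V_i,V_i)\subset\End E$. By Stokes' theorem, the functional
\begin{equation}\label{eq:covector}
\ell_\kappa(a,v)=\int_\Sigma\Tr(\kappa\wedge a)-\sum_i\int_{\dS}\Tr(\kappa_iv_i)
\end{equation}
vanishes on $\mathcal B$ if and only if $\nabla\kappa=0$ and $\kappa|_{\dS}=\sum_i\kappa_i$. In that case it is a covector on $M_\tau$, and $(\kappa,0)\in\mathcal Z$. Every covector arises in this way, as the proof of Proposition \ref{prop:poisson} will show.

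\begin{definition}
The {\em Goldman Poisson structure} of $M_\tau$ is
\[
\sigma(\ell_\kappa,\ell_{\tilde\kappa})=\int_\Sigma\Tr(\kappa\wedge\tilde\kappa).
\]
\end{definition}

The right side equals both $\ell_\kappa(\tilde\kappa,0)$ and $-\ell_{\tilde\kappa}(\kappa,0)$, so it depends only on the two covectors. This is the cup product form of the standard Poisson structure \cite{Go2,FR,LS}. On traces of loops it gives Goldman's intersection formula.

We employ the following notations.
\begin{itemize}
\item $\lambda$ is a complex number with $\re\lambda>0$, and
\[
\alpha=\frac1{1+|\lambda|^2}\in(0,1),\qquad p=p_1+\ii\,p_2=\frac{2\lambda}{1+|\lambda|^2},\qquad p_1>0.
\]
\item We fix a conformal metric on $\Sigma$ with area form $\vol$. Along $\dS$, $\mathbf n$ is the outward unit normal, $\mathbf t$ is the positive unit tangent, and $\mathbf n_\lambda=p_1\mathbf n+p_2\mathbf t$.
\item We fix smooth non-negative one-forms $\nu$ and $\nu_i$ on $\dS$, each of integral $1$, with $\nu_i$ supported in $C_i$.
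\item For $\beta\in\Omega^1(\End E)$, the parts of type $(1,0)$ and $(0,1)$ are $\beta'$ and $\beta''$, and $*\beta=-\ii\beta'+\ii\beta''$. Given a Hermitian metric on $E$, we put
\[
(\beta,\gamma)=\int_\Sigma\Tr(\beta\wedge*\gamma^*),\qquad \|\beta\|_\alpha^2=(1-\alpha)\|\beta'\|^2+\alpha\|\beta''\|^2 .
\]
\end{itemize}

Let $H$ be a Hermitian metric on $E$. There is a unique decomposition
\begin{equation}\label{eq:decomp}
\nabla=d_A+\lambda^{-1}\phi+\lambda\phi^*
\end{equation}
with $d_A$ unitary and $\phi\in\Omega^{1,0}(\End E)$. Indeed, if $\Psi$ is the self-adjoint part of $\nabla$, then
\begin{equation}\label{eq:Aphi}
\phi=p\Psi',\qquad d_A=\nabla-2\alpha\Psi'-2(1-\alpha)\Psi''.
\end{equation}
Put $\psi=\phi+\phi^*$. Let $\pi_i$ be the orthogonal projection onto $V_i$, and define a one-form on $\dS$ by
\[
W=\sum_i\tau_i\pi_i\nu_i-\mu_\tau(E)\,\Id\,\nu .
\]

\begin{definition}\label{def:harm}
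The metric $H$ is {\em $(\lambda,\tau)$-harmonic} if
\[
K(H):=d_A{*\psi}=0\ \text{ on }\Sigma,\qquad B(H):=W-*\psi|_{\dS}=0\ \text{ on }\dS .
\]
\end{definition}

Let $h$ be the matrix of $H$ in a parallel frame. Then $\Psi=-\frac12h^{-1}dh$, so $\nabla\Psi=2\Psi\wedge\Psi$. Put $\Upsilon=\alpha\Psi'-(1-\alpha)\Psi''$. By \eqref{eq:Aphi} we have $d_A\Psi'=\nabla\Upsilon=-d_A\Psi''$. Therefore
\begin{align}
K(H)&=-2\ii\,p_1\nabla\Upsilon=\ii\,p_1\big(\alpha\mathbb F^+_H-(1-\alpha)\mathbb F^-_H\big)\label{eq:K}\\
&=-p_1h^{-1}\big(h_{z\bar z}-\alpha h_{\bar z}h^{-1}h_z-(1-\alpha)h_zh^{-1}h_{\bar z}\big)\ii\,dz\wedge d\bar z,\label{eq:Kloc}
\end{align}
where $\mathbb F^+_H=\bar\partial(h^{-1}\partial h)$ and $\mathbb F^-_H=\partial(h^{-1}\bar\partial h)$ are the Chern curvatures for the two opposite complex structures of $\Sigma$. Moreover $*\psi=p_1{*\Psi}+p_2\Psi$, so
\begin{equation}\label{eq:Bloc}
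B(H)(\mathbf t)=W(\mathbf t)-\Psi(\mathbf n_\lambda)=W(\mathbf t)+\tfrac12h^{-1}\partial_{\mathbf n_\lambda}h .
\end{equation}

\begin{remark}
By \eqref{eq:K}, the equation $K(H)=0$ is the $\alpha$-Hermitian--Einstein equation of \cite{HMS,HH} for $I_-=-I_+$. It is also equivalent to $d_A\phi=0$. Together with the flatness of $\nabla$, it says that $(A,\phi)$ solves Hitchin's equations.
\end{remark}

For an $H$-self-adjoint endomorphism $s$, we set
\begin{equation}\label{eq:m}
m(H;s)=\int_\Sigma\Tr(sK(H))+\int_{\dS}\Tr(sB(H))=-(d_As,\psi)+\int_{\dS}\Tr(sW).
\end{equation}
Thus $H$ is $(\lambda,\tau)$-harmonic if and only if $m(H;\cdot)=0$. Note that $m(H;\Id)=0$ for every $H$. The following two identities take the place of a Donaldson functional.

\begin{proposition}\label{prop:id}
\begin{enumerate}
\item For $H_t=He^{ts}$ we have $\frac d{dt}m(H_t;s)=q_{H_t}(s)$, where
\[
q_H(s)=p_1\|\nabla s\|_\alpha^2+\sum_i\tau_i\int_{\dS}|(\Id-\pi_i)s\pi_i|^2\nu_i,
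\]
with norms and projections defined by $H$.
\item If $P$ is the orthogonal projection onto a parallel subbundle $E'$, then
\[
m(H;P)=p_1\|\nabla P\|^2_\alpha+\sum_i\tau_i\int_{\dS}\Tr(P\pi_i)\nu_i-\mu_\tau(E)\,\rk E' .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Comparing the coefficients of $\Psi'$ and $\Psi''$ gives $2\ii\,p_1\Upsilon+*\psi=c\Psi$, where $c=p_2+\ii(2\alpha-1)p_1$. By \eqref{eq:K} and Stokes' theorem,
\[
m(H;s)=2\ii\,p_1\int_\Sigma\Tr(\nabla s\wedge\Upsilon)-c\int_{\dS}\Tr(s\Psi)+\int_{\dS}\Tr(sW).
\]
Along $H_t$ we have $\dot\Psi=-\frac12(\nabla s)^*$ and $\dot\pi_i=\pi_is(\Id-\pi_i)$. The derivative of the first term is $p_1\|\nabla s\|_\alpha^2$. The derivative of the second is zero, because $\Tr(s\dot\Psi)=-\frac14d\,\Tr(s^2)$ is exact. The derivative of the third is the boundary term of $q$.

(2) With respect to $E=E'\oplus E'^\perp$, let $\beta$ be the upper right block of $\nabla$; the lower left block is zero. The only non-zero block of $\nabla P$ is $-\beta$. By \eqref{eq:Aphi}, the self-adjoint forms $d_AP$ and $\psi$ have upper right blocks $-(1-\alpha)\beta'-\alpha\beta''$ and $\frac12(p\beta'+\bar p\beta'')$, respectively. Also $d_AP$ has no diagonal blocks. Hence $-(d_AP,\psi)=p_1\|\beta\|^2_\alpha$.
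\end{proof}

The definitions cover the following moduli problems.

\begin{example}\label{ex}
\begin{enumerate}
\item If $Q_0$ is empty, then $M_\tau$ is the irreducible locus of $\mathcal X$.
\item If every $C_i$ is a circle, we get Simpson's filtered local systems \cite{S2}, with no constraint on the eigenvalues of the boundary monodromy.
\item If we put complete flags on some boundary circles and on disjoint arcs of the other circles, we get the framed local systems of Fock and Goncharov \cite{FG}. For the disc, $M_\tau$ is the stable quotient of a product of flag varieties by ${\rm PGL}_r$. For instance, $r=2$ and five arcs of equal weight give the del Pezzo surface of degree five.
\item A Stokes filtration is a flag along a boundary circle which is parallel except at finitely many points, where some of its members jump. Each member persists along an open arc or the whole circle. Shrinking the open arcs slightly to closed ones, we obtain a framed flat bundle. Transversality at the jumps is an open condition. So the $\tau$-stable Stokes filtered local systems of a given type, with free formal monodromy, form an open subset of $M_\tau$.
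\end{enumerate}
\end{example}

\section{The Hitchin--Kobayashi Correspondence}

\begin{lemma}\label{lem:easy}
Suppose that $\mathcal E$ admits a $(\lambda,\tau)$-harmonic metric $H$. Then $\mathcal E$ is an $H$-orthogonal direct sum of $\tau$-stable objects of equal slope. If $He^s$ is also $(\lambda,\tau)$-harmonic, then $s$ is an endomorphism of $\mathcal E$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto a parallel subbundle $E'\neq0$. At each point of $C_i$ we have $\Tr(P\pi_i)\geq\rk(E'\cap V_i)$, with equality only if $P$ and $\pi_i$ commute. Since $m(H;P)=0$, Proposition \ref{prop:id}(2) gives $\mu_\tau(E')\le\mu_\tau(E)$. If equality holds, then $\nabla P=0$ and $P$ preserves $V_i$ wherever $\nu_i>0$. Since both are parallel, $P$ preserves $V_i$ along all of $C_i$. So $\mathcal E$ splits orthogonally into two objects of the same slope, and $H$ is $(\lambda,\tau)$-harmonic on each. Induction on the rank proves the first claim.

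For the second claim, Proposition \ref{prop:id}(1) gives $q_H(s)=0$. So $s$ is parallel and, as before, it preserves every $V_i$.
\end{proof}

For the converse we use the continuity method. Choose a metric $H_1$ with $B(H_1)=0$. This is possible because, by \eqref{eq:Bloc}, the condition only prescribes the normal derivative of the metric in terms of its boundary values. Write $K(H_1)=k_1\vol$ and set $H_0=H_1e^{k_1}$. For $H=H_0e^s$ and $\varepsilon\in[0,1]$, consider the perturbed problem
\begin{equation}\label{eq:eps}
K(H)+\varepsilon s\,\vol=0,\qquad B(H)=0 .
\end{equation}
Let $J$ be the set of $\varepsilon\in(0,1]$ for which it has a smooth solution. By construction $H_1$ is a solution for $\varepsilon=1$.

At a solution $H$, let $L_\varepsilon\eta$ be the derivative of the two left sides of \eqref{eq:eps} along $He^{t\eta}$. It consists of a self-adjoint two-form on $\Sigma$ and a self-adjoint one-form on $\dS$. We pair such data with endomorphisms as in \eqref{eq:m}, and we write the pairing as $\langle\!\langle\cdot,\cdot\rangle\!\rangle$.

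\begin{proposition}\label{prop:lin}
\begin{enumerate}
\item $J$ is a non-empty open subset of $(0,1]$.
\item Let $\mathcal E$ be $\tau$-stable and let $H$ be $(\lambda,\tau)$-harmonic. Then $\ker L_0=\mathbb R\,\Id$, and the image of $L_0$ consists of all data which pair to zero with $\Id$. Moreover, if $\mathcal E,\lambda,\tau$ vary smoothly, then $H$ extends locally to a smooth family of harmonic metrics.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:Kloc} and \eqref{eq:Bloc}, the principal part of $L_\varepsilon$ is diagonal. Each entry is a multiple of the Laplacian with boundary operator $\frac12\partial_{\mathbf n_\lambda}$. As $\mathbf n_\lambda$ is transverse to $\dS$, this is an elliptic boundary problem \cite{ADN}, homotopic through such problems to the Neumann problem. So $L_\varepsilon$ is Fredholm of index zero on H\"older spaces.

The space of Hermitian metrics on a vector space has non-positive curvature, so $\frac12{\rm dist}(H_0,\cdot)^2$ has Hessian at least $1$. This says that $\Tr(\eta\dot s)\geq|\eta|_H^2$. By Proposition \ref{prop:id}(1),
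\[
\langle\!\langle L_\varepsilon\eta,\eta\rangle\!\rangle\geq q_H(\eta)+\varepsilon\int_\Sigma|\eta|^2_H\vol .
\]
For $\varepsilon>0$ the operator is therefore invertible, and (1) follows from the implicit function theorem.

If $L_0\eta=0$, then $q_H(\eta)=0$. So $\eta$ is an endomorphism of $\mathcal E$, hence a scalar. The image of $L_0$ thus has codimension one, and it annihilates $\Id$ because $m(\cdot\,;\Id)=0$. Finally, conjugate $(K,B)(He^\eta)$ by $e^{\eta/2}$. The result lies in the fixed space of $H$-self-adjoint data which annihilate $\Id$, for all values of the parameters. The last claim follows from the implicit function theorem on $\{\int_\Sigma\Tr(\eta)\vol=0\}$.
\end{proof}

Below, $C$ denotes constants which are independent of $\varepsilon$ and of the solution.

\begin{proposition}\label{prop:C0}
A solution of \eqref{eq:eps} with $\varepsilon>0$ satisfies
\[
\int_\Sigma\Tr(s)\vol=0,\qquad \sup_\Sigma|s|\le C(1+\|s\|_{L^2}),\qquad \varepsilon\|s\|^2_{L^2}\le C(1+\|s\|_{L^2}).
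\]
\end{proposition}

\begin{proof}
The first identity follows from $m(H;\Id)=0$. Put $f=e^s$ and $w=\log\Tr(f+f^{-1})$, so that $w$ is comparable to $1+|s|$. For any holomorphic bundle one has the standard inequality
\[
-\tfrac12d{*d}\log\Tr f\le\frac{\Tr\big(\ii f(\mathbb F_H-\mathbb F_{H_0})\big)}{\Tr f};
\]
see the proof of \cite[Lemma 3.1]{S1}. Apply it to $E\oplus E^*$ for both complex structures of $\Sigma$, and add the results with weights $\alpha$ and $1-\alpha$. By \eqref{eq:K} we obtain
\[
-\frac{p_1}2d{*dw}\le\frac{\Tr\big((f-f^{-1})(K(H)-K(H_0))\big)}{\Tr(f+f^{-1})}\le C\,\vol,
\]
since $K(H)=-\varepsilon s\,\vol$ and $\Tr((f-f^{-1})s)\geq0$.

Next, $d\,\Tr f^{\pm1}=\mp2\Tr\big(f^{\pm1}(\Psi_H-\Psi_{H_0})\big)$. On the boundary, $\Psi_H(\mathbf n_\lambda)=W(\mathbf t)$ and $0\le\Tr(f^{\pm1}\pi_i)\le\Tr f^{\pm1}$. Hence $|\partial_{\mathbf n_\lambda}w|\le C$. Multiply the interior inequality by $w^k$, $k\ge1$, and integrate by parts. Since $\int_{\dS}w^kdw=0$, the tangential derivative drops out, and
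\[
k\int_\Sigma w^{k-1}|dw|^2\le C\int_\Sigma w^k+C\int_{\dS}w^k .
\]
Moser iteration, with the Sobolev and trace inequalities, gives $\sup w\le C\|w\|_{L^2}$. This is the second claim. Finally, by Proposition \ref{prop:id}(1),
\[
\varepsilon\|s\|_{L^2}^2=-m(H;s)\le-m(H_0;s)\le C\sup|s| .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:Ck}
A family of solutions of \eqref{eq:eps} on which $\sup|s|$ is bounded is bounded in $C^k(\Sigma)$ for every $k$.
\end{proposition}

\begin{proof}
We work in parallel frames over conformal discs and half-discs. By \eqref{eq:Kloc} and \eqref{eq:Bloc}, the equations take the form
\begin{equation}\label{eq:sys}
h_{z\bar z}=\alpha h_{\bar z}h^{-1}h_z+(1-\alpha)h_zh^{-1}h_{\bar z}+\varepsilon\,G_1(z,h),\qquad \partial_{\mathbf n_\lambda}h=G_2(z,h),
\end{equation}
where $G_1,G_2$ are smooth. The matrices $h$ and $h^{-1}$ are bounded. It suffices to bound $dh$, for then the $L^q$ and Schauder estimates \cite{ADN} bound all derivatives.

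Suppose that $\max|dh|\to\infty$ along a sequence. Rescale about the maximum points so that the maximum becomes $1$. By the $L^q$ estimates, a subsequence converges in $C^1_{\rm loc}$ on a plane or a closed half-plane. The limit $h$ is smooth and non-constant, $h^{\pm1}$ are bounded, and \eqref{eq:sys} holds with $G_1=G_2=0$. So $w=\Tr h$ satisfies $\Delta w\geq c|dh|^2$ for some $c>0$, and the form $p_1{*dw}+p_2dw$ restricts to zero on the boundary. For a compactly supported function $\varrho$, Stokes' theorem gives
\[
cp_1\int\varrho^2|dh|^2\le-\int d(\varrho^2)\wedge(p_1{*dw}+p_2dw)\le C\int|\varrho|\,|d\varrho|\,|dh| .
\]
Hence $\int\varrho^2|dh|^2\le C\int|d\varrho|^2$. Logarithmic cutoff functions tend to $1$ and make the right side tend to zero. So $h$ is constant, a contradiction.
\end{proof}

The last three propositions show that $J=(0,1]$. They also show that a $(\lambda,\tau)$-harmonic metric exists if $\|s\|_{L^2}$ stays bounded along a sequence of solutions with $\varepsilon\to0$. The remaining case contradicts stability.

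\begin{lemma}\label{lem:destab}
If there are solutions $H_0e^{s_k}$ of \eqref{eq:eps} with $\varepsilon_k>0$ and $l_k=\|s_k\|_{L^2}\to\infty$, then $\mathcal E$ is not $\tau$-stable.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:C0}, the endomorphisms $u_k=s_k/l_k$ are uniformly bounded. For $R\le l_k$, Proposition \ref{prop:id}(1) gives
\[
m(H_0;u_k)+\int_0^Rq_{H_0e^{tu_k}}(u_k)\,dt\le m(H_0e^{s_k};u_k)=-\varepsilon_kl_k\le0 .
\]
Taking $R=1$, we see that $u_k$ is bounded in $L^2_1$. A subsequence converges to a bounded self-adjoint $u$, weakly in $L^2_1$, and strongly in $L^2$ and almost everywhere on both $\Sigma$ and $\dS$. We have $\|u\|_{L^2}=1$ and $\int_\Sigma\Tr(u)\vol=0$.

The norm of $\beta$ for $H_0e^{tu_k}$ is the $H_0$-norm of $e^{tu_k/2}\beta e^{-tu_k/2}$. For fixed $t$, the forms $e^{tu_k/2}(\nabla u_k)e^{-tu_k/2}$ converge weakly in $L^2$ to the corresponding form for $u$, and the boundary terms of $q$ converge. By lower semicontinuity and Fatou's lemma, and then letting $R\to\infty$,
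\begin{equation}\label{eq:limit}
m(H_0;u)+\int_0^\infty q_{H_0e^{tu}}(u)\,dt\le0 .
\end{equation}

Work at a point in an orthonormal eigenbasis of $u$, with eigenvalues $u_a$. The entry $(\nabla u)_{ab}$ enters \eqref{eq:limit} with weight $e^{t(u_a-u_b)}$. So almost everywhere
\begin{equation}\label{eq:triang}
(\nabla u)_{ab}=0\quad\text{whenever }u_a\geq u_b .
\end{equation}
In particular $d\,\Tr(u^j)=0$ for all $j$. The distinct eigenvalues $e_1<\dots<e_n$ of $u$ are therefore constant, and $n\ge2$ by the normalizations of $u$.

Let $P_j$ be the spectral projection for $\{e_1,\dots,e_j\}$. It is a polynomial in $u$, so it lies in $L^2_1$. By \eqref{eq:triang}, the entry $(\nabla P_j)_{ab}$ vanishes unless $u_a\le e_j<u_b$. Hence $(\Id-P_j)\nabla P_j=0$. In a parallel frame, the image of $P_j$ is thus an $L^2_1$ map to a Grassmannian with zero derivative. So it is a parallel subbundle $E_j$. It follows that the $P_j$ are smooth, and so is
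\[
u=e_n\Id-\sum_{j<n}(e_{j+1}-e_j)P_j .
\]

For $t\geq0$ put $H^t=H_0e^{tu}$. By Proposition \ref{prop:id}(1), inequality \eqref{eq:limit} says that $\lim_{t\to\infty}m(H^t;u)\le0$. Each $P_j$ is also the $H^t$-orthogonal projection onto $E_j$, so we can compute this limit by Proposition \ref{prop:id}(2). The $H^t$-norm of $\nabla P_j$ tends to zero, since only entries with $u_a<u_b$ occur. The map $e^{tu/2}$ is an isometry from $H^t$ to $H_0$ which commutes with $P_j$. As $t\to\infty$, the subspace $e^{tu/2}V_i$ tends to the graded space $\bigoplus_j(V_i\cap E_j)/(V_i\cap E_{j-1})$, placed in the eigenspaces of $u$. Therefore $\Tr(P_j\pi_i)\to\rk(E_j\cap V_i)$, where $\pi_i$ is defined by $H^t$. We conclude that
\[
\sum_{j<n}(e_{j+1}-e_j)\,\rk(E_j)\big(\mu_\tau(E)-\mu_\tau(E_j)\big)\le0 .
\]
So one of the $E_j$ violates stability.
\end{proof}

Thus every $\tau$-stable object has a $(\lambda,\tau)$-harmonic metric. For objects of equal slope, the direct sum of such metrics is again $(\lambda,\tau)$-harmonic. Together with Lemma \ref{lem:easy}, this proves the correspondence.

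\begin{theorem}\label{thm:HK}
Let $\re\lambda>0$. A framed flat bundle over $\Sigma$ is $\tau$-polystable if and only if it admits a $(\lambda,\tau)$-harmonic metric. This metric is smooth up to the boundary, and it is unique up to automorphisms.
\end{theorem}

\section{The Generalized K\"ahler Structure}

We now fix the smooth Hermitian bundle $(E,H)$ and vary the other data. Let $\mathcal C$ be the space of triples $\mathbf x=(A,\phi,V)$, where $A$ is a unitary connection, $\phi\in\Omega^{1,0}(\End E)$, and the $V_i\subset E|_{C_i}$ are smooth nested subbundles of ranks $r_i$. The last expression in \eqref{eq:m} defines $m(\mathbf x;s)$ on $\mathcal C$, and it does not involve $\lambda$. For $\zeta\in\mathbb C^*$, put
\[
\nabla^\zeta=d_A+\zeta^{-1}\phi+\zeta\phi^* .
\]
Let $\mathcal S_\lambda$ be the set of $\mathbf x\in\mathcal C$ such that $m(\mathbf x;\cdot)=0$ and $(E,\nabla^\lambda,V)$ is a $\tau$-stable framed flat bundle.

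For a tangent vector $y=(\dot A,\dot\phi,v)$ of $\mathcal C$, we write $a_\zeta(y)=\dot A+\zeta^{-1}\dot\phi+\zeta\dot\phi^*$. The pair $(a_\zeta,v)$ determines $y$. Let $\mathbb I_\zeta$ be the complex structure which multiplies this pair by $\ii$. Define
\[
\langle y,\tilde y\rangle=\re\big(a_1(y),a_1(\tilde y)\big)+2\sum_i\tau_i\int_{\dS}\re\langle v_i,\tilde v_i\rangle\nu_i,\qquad \Omega(y,\tilde y)=\langle\mathbb I_1y,\tilde y\rangle .
\]
We write $\Omega=\Omega_\Sigma+\Omega_\partial$ for the interior and boundary parts. With $\dot A=\ii\chi$, we have
\begin{equation}\label{eq:darboux}
\Omega_\Sigma(y,\tilde y)=\int_\Sigma\Tr\big(\dot\psi_y\wedge*\chi_{\tilde y}-\chi_y\wedge*\dot\psi_{\tilde y}\big).
\end{equation}
This part has constant coefficients, and $\Omega_\partial$ is an average of K\"ahler forms of Grassmannians. So $\Omega$ is closed. It is invariant under unitary gauge transformations.

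For skew-adjoint $\xi$, the tangent vector $\xi^\sharp$ defined by $\nabla^\zeta$ is independent of $\zeta$. Let $\mathcal O$ be the space of these vectors.

\begin{lemma}\label{lem:alg}
For tangent vectors $y,\tilde y$ of $\mathcal C$ and self-adjoint $s$, we have
\begin{align}
\Omega(\mathbb I_\lambda y,\tilde y)&=-\Omega(y,\mathbb I_{1/\lambda}\tilde y),\label{eq:conj}\\
\Omega(y,\mathbb I_\lambda y)&=p_1\|a_1(y)\|^2+2\sum_i\tau_i\int_{\dS}|v_i|^2\nu_i,\label{eq:tame}\\
dm(y;s)&=\Omega\big((\ii s)^\sharp,y\big).\label{eq:moment}
\end{align}
\end{lemma}

\begin{proof}
On the components $v$, all the $\mathbb I_\zeta$ agree, and the first two identities are clear. For the other components we use the $(0,1)$-forms $Y_1=\dot A''$ and $Y_2=\dot\phi^*$ as coordinates. Then
\[
a_\zeta''=Y_1+\zeta Y_2,\qquad (a_\zeta')^*=\bar\zeta^{-1}Y_2-Y_1,\qquad \|a_1\|^2=2\|Y_1\|^2+2\|Y_2\|^2 .
\]
So $\mathbb I_\zeta$ acts on $(Y_1,Y_2)$ as $\ii S_\zeta$, where
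\[
S_\zeta=\frac1{1+|\zeta|^2}\begin{pmatrix}1-|\zeta|^2&2\zeta\\2\bar\zeta&|\zeta|^2-1\end{pmatrix}
\]
is a Hermitian involution. The relations $S_1S_\lambda=S_{1/\lambda}S_1$ and $S_1S_\lambda+S_\lambda S_1=2p_1$ give \eqref{eq:conj} and \eqref{eq:tame}.

Differentiating \eqref{eq:m}, with $\dot\pi_i=v_i+v_i^*$, we find
\[
dm(y;s)=(\ii[\psi,s],\chi)-(d_As,\dot\psi)+2\sum_i\tau_i\int_{\dS}\re\langle(\Id-\pi_i)s\pi_i,v_i\rangle\nu_i .
\]
The vector $(\ii s)^\sharp$ has components $\chi=d_As$, $\dot\psi=\ii[\psi,s]$ and $v_i=-\ii(\Id-\pi_i)s\pi_i$. Comparison with \eqref{eq:darboux} proves \eqref{eq:moment}.
\end{proof}

At a point of $\mathcal S_\lambda$, let $\mathcal Z_\lambda\supset\mathcal B_\lambda$ be the spaces $\mathcal Z\supset\mathcal B$ of $(E,\nabla^\lambda,V)$, viewed as spaces of tangent vectors of $\mathcal C$. Thus $\mathcal B_\lambda=\mathcal O+\mathbb I_\lambda\mathcal O$. Put
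\[
\mathcal T_\lambda=\{y\in\mathcal Z_\lambda:\ dm(y;\cdot)=0\}.
\]
This space contains $\mathcal O$, by gauge invariance. The next proposition contains the symmetry on which the construction rests.

\begin{proposition}\label{prop:sym}
We have $\mathcal S_\lambda=\mathcal S_{1/\lambda}$. At each point of this set,
\[
\mathcal T_\lambda=\mathcal T_{1/\lambda},\qquad \mathcal Z_\lambda=\mathcal T_\lambda\oplus\mathbb I_\lambda\mathcal O .
\]
\end{proposition}

\begin{proof}
Put $c=\ii(\lambda^{-1}-\lambda)$. Everywhere on $\mathcal C$ we have
\[
\nabla^\lambda-\nabla^{1/\lambda}=c\,{*\psi},\qquad (\nabla^\lambda)^2-(\nabla^{1/\lambda})^2=c\,d_A{*\psi}.
\]
Since the subbundles are nested, $W$ commutes with $\pi_i$ along $C_i$. Hence the second fundamental forms of $V_i$ for the two connections differ by
\[
c\,(\Id-\pi_i)(*\psi|_{\dS}-W)\pi_i .
\]
So the equations which say that $(E,\nabla^\lambda,V)$ is a framed flat bundle differ from those for $\nabla^{1/\lambda}$ by terms linear in $d_A{*\psi}$ and $*\psi|_{\dS}-W$. The two systems therefore agree where $m=0$, and their linearizations agree on $\ker dm$.

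By Lemma \ref{lem:easy} and Proposition \ref{prop:moduli}(1), a solution fails to be stable exactly when $(A,\phi,V)$ splits as a non-trivial orthogonal direct sum. This condition is the same for $\lambda$ and $1/\lambda$. The first two assertions follow.

Replacing $H$ by $He^{ts}$ is equivalent to keeping $H$ and replacing $(\nabla^\lambda,V)$ by $(e^{ts/2}\nabla^\lambda e^{-ts/2},e^{ts/2}V)$. The velocity of this path is $\frac12\mathbb I_\lambda(\ii s)^\sharp$. Hence
\[
dm\big(\mathbb I_\lambda(\ii s)^\sharp;\cdot\big)=2\langle\!\langle L_0s,\cdot\rangle\!\rangle .
\]
As $dm(y;\Id)=0$ for every $y$, the direct sum decomposition follows from Proposition \ref{prop:lin}(2).
\end{proof}

From now on we write $\mathcal S=\mathcal S_\lambda$, $\mathcal T=\mathcal T_\lambda$ and $\mathbb I_\pm=\mathbb I_{\lambda^{\pm1}}$. Let $\mathcal N$ be the quotient of $\mathcal S$ by unitary gauge transformations. By Theorem \ref{thm:HK}, applied to $\lambda$ and to $\lambda^{-1}$, both maps
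\[
\Phi_\pm:\mathcal N\to M_\tau,\qquad \Phi_\pm[A,\phi,V]=[E,\nabla^{\lambda^{\pm1}},V],
\]
are bijections. By Proposition \ref{prop:lin}(2), their inverses lift locally to smooth families in $\mathcal S$, which we call local sections. So $\Phi_-\Phi_+^{-1}$ and its inverse are smooth. We identify $\mathcal N$ with $M_\tau$ by $\Phi_+$, and we let $I_\pm$ be the pull-backs of the natural complex structure by $\Phi_\pm$. Both are integrable.

By Proposition \ref{prop:sym}, the tangent space of $\mathcal N$ is
\[
\mathcal Z_\lambda/\mathcal B_\lambda\cong\mathcal T/\mathcal O\cong\mathcal Z_{1/\lambda}/\mathcal B_{1/\lambda}.
\]
By \eqref{eq:moment} we have $\Omega(\mathcal O,\mathcal T)=0$, so $\Omega$ induces a two-form $F$ on $\mathcal N$. It is smooth and closed, being the pull-back of $\Omega$ by any local section.

\begin{proposition}\label{prop:GK}
$(F,I_+,I_-)$ is a generalized K\"ahler structure of symplectic type.
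\end{proposition}

\begin{proof}
Put $\mathcal T_\pm=\mathcal T\cap\mathbb I_\pm\mathcal T$. Given $y\in\mathcal T$, Proposition \ref{prop:sym} lets us write $\mathbb I_+y=y_1+\mathbb I_+\eta$ with $y_1\in\mathcal T$ and $\eta\in\mathcal O$. Then $y-\eta\in\mathcal T_+$. So every class in $\mathcal T/\mathcal O$ has a representative $w\in\mathcal T_+$, and $I_+[w]=[\mathbb I_+w]$. The same holds with the other sign. For $w\in\mathcal T_+$ and $\tilde w\in\mathcal T_-$, identity \eqref{eq:conj} gives
\[
F(I_+[w],[\tilde w])=\Omega(\mathbb I_+w,\tilde w)=-\Omega(w,\mathbb I_-\tilde w)=-F([w],I_-[\tilde w]).
\]
By \eqref{eq:tame}, for $w\in\mathcal T_+$ we have
\begin{equation}\label{eq:metric}
g([w],[w])=F([w],I_+[w])=p_1\|a_1(w)\|^2+2\sum_i\tau_i\int_{\dS}|v_i|^2\nu_i .
\end{equation}
If this vanishes, then $\dot A=\dot\phi=0$. The linearized equations then say that each $v_i$ is parallel. It vanishes where $\nu_i>0$, so it is zero. This proves \eqref{eq:GK}. In particular $F$ is non-degenerate.
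\end{proof}

\begin{proposition}\label{prop:poisson}
The associated holomorphic Poisson structure is $(\lambda^{-1}-\lambda)\sigma$.
\end{proposition}

\begin{proof}
For $w\in\mathcal T_-$, consider the complexified vector $X=w+\ii\,\mathbb I_-w\in\mathcal T\otimes\mathbb C$. By \eqref{eq:conj}, the functional
\[
\ell(y)=\Omega(X,y)=\Omega(w,y)-\ii\,\Omega(w,\mathbb I_+y)
\]
is $\mathbb I_+$-complex linear on the whole tangent space of $\mathcal C$. So it has the form \eqref{eq:covector} in the variables $(a_\lambda,v)$, for some smooth $\kappa$ and $\kappa_i$. It vanishes on $\mathcal O$, hence on $\mathcal B_\lambda$. Thus $\ell=\ell_\kappa$ is a $(1,0)$-covector of $M_\tau$, and $[X]$ is its $F$-dual vector. Its real part is $F([w],\cdot)$, so every $(1,0)$-covector arises in this way.

Let $\tilde X$ and $\tilde\kappa$ come from a second vector of $\mathcal T_-$. We must compute $\Omega(X,\tilde X)$. The boundary components of $X$ and $\tilde X$ are of type $(0,1)$, and $\Omega_\partial$ is of type $(1,1)$. So $\Omega_\partial(X,\tilde X)=0$.

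For the interior part put $c_\pm=\frac12(\lambda^{-1}\pm\lambda)$, so that
\[
a_\lambda=\ii\chi+c_+\dot\psi+\ii\,c_-{*\dot\psi}.
\]
We identify the complexification of the self-adjoint one-forms with $\Omega^1(\End E)$, and we extend this formula and \eqref{eq:darboux} complex linearly. The identity $\Omega_\Sigma(\tilde X,y)=\int_\Sigma\Tr(\tilde\kappa\wedge a_\lambda(y))$ holds for all $y$, and it gives
\[
\dot\psi_{\tilde X}=\ii\,{*\tilde\kappa},\qquad \chi_{\tilde X}=-c_+{*\tilde\kappa}-\ii\,c_-\tilde\kappa .
\]
Since $*^2=-1$, it follows that $a_\lambda(\tilde X)=2c_-\tilde\kappa$. Therefore
\[
\Omega(X,\tilde X)=\int_\Sigma\Tr\big(\kappa\wedge a_\lambda(\tilde X)\big)=(\lambda^{-1}-\lambda)\int_\Sigma\Tr(\kappa\wedge\tilde\kappa).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:complete}
If $\tau$ is generic, then $g$ is complete.
\end{proposition}

\begin{proof}
The norm $\|\psi\|$ is a function on $\mathcal N$. Since $\|\dot\psi\|\le\|a_1\|$, formula \eqref{eq:metric} shows that it is $p_1^{-1/2}$-Lipschitz for $g$. So it suffices to prove that this function is proper. Note that $\|\psi\|=|p|\,\|\Psi\|$.

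Fix a free homotopy class of loops, and an immersed annulus in $\Sigma$ whose circles lie in this class. By Fubini's theorem and the Cauchy--Schwarz inequality, one of these circles satisfies $\oint|\Psi|\le C\|\Psi\|$, where $C$ depends only on the annulus. A parallel section $e\ne0$ satisfies $|d\log|e|_H|\le|\Psi|$. So the eigenvalues of the monodromy have modulus at most $e^{C\|\Psi\|}$.

Hence each trace function is bounded on each sublevel set of $\|\psi\|$. Finitely many trace functions embed $\mathcal X$ as a closed subvariety of an affine space. Since $M_\tau\to\mathcal X$ is proper by Proposition \ref{prop:moduli}, the sublevel sets are compact.
\end{proof}

Local sections define universal families $(\mathbf E,\mathbf V_i)$ which glue up to scalars. Evaluating at a point of $C_i$, we get a vector bundle $\Hom(\mathbf V_i,\mathbf E)$ over $M_\tau$.

\begin{proposition}\label{prop:class}
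In $H^2(M_\tau,\mathbb R)$ we have $[F]=\frac{2\pi}r\sum_i\tau_i\,c_1(\Hom(\mathbf V_i,\mathbf E))$.
\end{proposition}

\begin{proof}
This is the Duistermaat--Heckman argument. By a partition of unity, choose a unitary connection $\delta+\Gamma$ on $\mathbf E$ in the directions of $M_\tau$, defined up to scalars which are constant along $\Sigma$. Here $\delta$ is the exterior derivative of $M_\tau$. Let $\Theta$ be its curvature, and let $\Theta_i$ be the curvature of the induced connection on $\mathbf V_i$.

The one-form $\vartheta(y)=(\psi,\chi_y)$ on $\mathcal C$ is a primitive of $\Omega_\Sigma$. On $\mathcal S$, formula \eqref{eq:m} gives $\vartheta((\ii s)^\sharp)=\int_{\dS}\Tr(sW)$. For a local section $\mathbf x$, the form $\theta=\vartheta(\delta\mathbf x-\Gamma^\sharp)$ is independent of the section, so it is defined on all of $M_\tau$. At a given point we choose the section so that $\Gamma=0$ there. Then
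\begin{align*}
\mathbf x^*\Omega_\Sigma&=\delta\theta-\int_{\dS}\Tr(\ii\,\Theta W),\\
\mathbf x^*\Omega_\partial&=\sum_i\tau_i\int_{\dS}\big(\Tr(\ii\,\Theta\pi_i)-\Tr(\ii\,\Theta_i)\big)\nu_i,
\end{align*}
where the second line is the Gauss equation $\Theta_i=\pi_i(\Theta+\delta\pi_i\wedge\delta\pi_i)\pi_i$. Adding the two lines gives
\[
F=\delta\theta+\sum_i\tau_i\int_{\dS}\Big(\frac{r_i}r\Tr(\ii\,\Theta)\,\nu-\Tr(\ii\,\Theta_i)\,\nu_i\Big).
\]
The forms $\Tr\,\Theta$ at different points of $\Sigma$ differ by exact forms on $M_\tau$. So we may replace $\nu$ by $\nu_i$ in the $i$-th term without changing the class. The integral is then $2\pi/r$ times an average of first Chern forms of $\Hom(\mathbf V_i,\mathbf E)$.
\end{proof}

By Proposition \ref{prop:lin}(2), the local sections can be chosen smooth in $(\lambda,\tau)$, so $F$ and $I_\pm$ are smooth in these parameters. Together with Propositions \ref{prop:GK}--\ref{prop:class}, this proves the main theorem.

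\begin{theorem}\label{thm:main}
For every $\lambda$ with $\re\lambda>0$, the moduli space $M_\tau$ carries a generalized K\"ahler structure of symplectic type $(F,I_+,I_-)$ with the following properties.
\begin{enumerate}
\item $I_+$ is the natural complex structure, and the associated holomorphic Poisson structure is $(\lambda^{-1}-\lambda)\sigma$.
\item If $\tau$ is generic, then the metric is complete.
\item The structure depends smoothly on $(\lambda,\tau)$ as long as the bundle remains stable, and $[F]=\frac{2\pi}{r}\sum_i\tau_i\,c_1(\Hom(\mathbf V_i,\mathbf E))$.
\end{enumerate}
\end{theorem}

In particular, let $\tau_0$ lie on a wall. Then $M_{\tau_0}$ is an open subset of the moduli spaces of the adjacent chambers. On this subset, their generalized K\"ahler structures converge locally smoothly, as $\tau\to\tau_0$, to the structure of $M_{\tau_0}$.

\begin{corollary}\label{cor:all}
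Let $\tau$ be generic. For every $t\in\mathbb C$, the complex manifold $M_\tau$ carries a complete generalized K\"ahler structure of symplectic type with Poisson structure $t\sigma$ and symplectic class $\frac{2\pi}{r}\sum_i\tau_i\,c_1(\Hom(\mathbf V_i,\mathbf E))$.
\end{corollary}

\begin{proof}
Choose $c>0$ with $c|t|<2$. The two roots of $\lambda^{-1}-\lambda=ct$ have product $-1$, and they are not purely imaginary. So one of them has positive real part. Apply Theorem \ref{thm:main} to this root and to the weights $\tau/c$, which define the same moduli space. Then multiply $F$ by $c$.
\end{proof}

\begin{remark}
For $\lambda=1$ we have $I_+=I_-$, and the structure is K\"ahler. Suppose that $\lambda\neq1$. If the torsion $db$ vanishes, then $I_\pm$ are parallel, so $\sigma$ has locally constant rank. The torsion is therefore non-zero whenever the rank of $\sigma$ jumps, as it does on the del Pezzo surface of Example \ref{ex}(3).
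\end{remark}

\end{document}
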